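\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{im}

\title{Regularity of Stationary Measures for Finitely Supported\\
Random Walks on Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The existence, uniqueness and dimension of stationary measures for products of
random matrices have been studied at length. It is much less clear when these
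measures have densities, if the steps take only finitely many values. For
$\SL_2(\Z)$ they never do, and the standard examples with regular densities
generate dense subgroups. I show that for $d\ge3$ every lattice in $\SL_d(\R)$
carries a symmetric, finitely supported, generating measure whose stationary
measures on all the Grassmannians have densities of positive Sobolev regularity.
For $\SL_d(\Z)$ acting on projective space, I determine exactly how much
regularity is possible: a density in $H^s$ occurs if and only if $s<(d-2)/2$.
The construction rounds a large diagonal matrix to the lattice and bounds the
essential norm of the transfer operator. The converse shows that the stationary
measure avoids small neighborhoods of rational points, more strongly than a
density in $H^{(d-2)/2}$ can.
\end{abstract}

\section{Introduction}

Draw matrices $\gamma_1,\gamma_2,\ldots$ independently from a probability measure
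$\mu$ on $\SL_d(\R)$, and form the products $w_n=\gamma_1\cdots\gamma_n$. Under a
mild non-degeneracy condition, $w_n$ sends most lines in $\R^d$ close to a single
random line. The law $\nu$ of that line is the unique $\mu$-stationary measure on
projective space, and there is a similar measure on each Grassmannian. Suppose
that $\mu$ has finite support and generates a discrete group, such as $\SL_d(\Z)$.
Must $\nu$ be singular? If it can have a density, how smooth can the density be?

These questions measure how well a walk with finitely many moves can imitate a
diffusion. Furstenberg \cite{Fur71} showed that a lattice carries a random walk
with the same limiting distribution as Brownian motion on the symmetric space,
and used this to prove rigidity theorems; see also \cite{LS}. The step
distributions in that construction have infinite support.

With finite support, the first results were negative. Guivarc'h and Le Jan
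\cite{GLJ} proved that $\nu$ is singular for the modular group, and the same holds
for every non-cocompact lattice in $\SL_2(\R)$ \cite{DKN,BHM}. Kaimanovich and Le
Prince \cite{KLP} constructed singular examples on every countable Zariski dense
subgroup of $\SL_d(\R)$, by bounding the dimensions of the stationary measures on
Grassmannians. They conjectured that finite support always makes the stationary
measure on the flag space singular.

The conjecture was refuted by B\'ar\'any, Pollicott and Simon \cite{BPS} and by
Bourgain \cite{Bou}, whose examples on $\SL_2(\R)$ have densities with any
prescribed finite number of derivatives. Benoist and Quint \cite{BQ18} extended
Bourgain's theorem to all semisimple groups; for further examples see
\cite{Leq,Kit}. The steps in \cite{Bou,BQ18} lie very close to the identity, and
generate a dense subgroup.

For discrete groups, attention has stayed on proving singularity, for instance
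for classes of cocompact Fuchsian groups \cite{KT} and for groups of infinite
covolume in higher rank \cite{LTV}. When $d=2$, the flag space is the projective
line. When $d\ge3$ the singularity problem splits in two, one version for
complete flags and one for projective space and the Grassmannians. The dimension
theory of the second version is well developed \cite{Rap,LL,LPX}, but full
dimension does not give a density, still less a regular one.

This paper settles the second version. For every $d\ge3$ and every lattice, there
is a symmetric, finitely supported, generating $\mu$ whose stationary measures on
all the Grassmannians have densities in a Sobolev space $H^s$ with $s>0$
(Theorem \ref{thm:all}). If symmetry is dropped and one Grassmannian is singled
out, the exponent can be made to grow with $d$; on projective space every
$s<(d-2)/2$ is attained (Theorem \ref{thm:one}). For integer matrices this is the
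exact limit, since no density lies in $H^{(d-2)/2}$ (Theorem \ref{thm:converse}).
The arithmetic obstruction that forces singularity when $d=2$ thus survives in
higher dimensions, as a ceiling on smoothness. I know of no earlier finitely
supported walk on a lattice with a stationary density of positive Sobolev
regularity. I make no claim about complete flags.

The construction uses the symbol calculus to control a transfer operator at high
frequencies. This way of exploiting dynamics on the cotangent bundle goes back to
work on partially expanding maps \cite{AGT,Fau}, and was applied to random
diffeomorphisms by DeWitt and Dolgopyat \cite{DD}. The passage from an essential
spectral gap to a density follows \cite{BQ18}, and the use of mixing to find
lattice elements is as in \cite{EM}. What is added here is a choice of steps, far
from the identity, for which these tools give a gap. The converse combines a
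stopping time with the large deviation bounds of Le Page \cite{LeP}. Two
elementary energy estimates are left to Appendix \ref{app:energy}.

\section{Preliminaries and Notation}

Throughout, $d\ge3$, $G=\SL_d(\R)$ and $K=\mathrm{SO}(d)$. Single bars denote the
Euclidean norm of a vector or the Hilbert--Schmidt norm of a matrix, and double
bars the operator norm. The orthogonal projection onto a subspace $F$ is $\pi_F$.
The letters $C$ and $c$ are positive constants which may change from line to line.

For $1\le j\le d-1$, let $M_j$ be the Grassmannian of $j$-planes in $\R^d$, with
its standard metric and its $K$-invariant probability measure $m$. Let
$\alpha(g,E)$ be the factor by which $g\in G$ multiplies $j$-dimensional volume in
$E\in M_j$. The tangent space at $E$ is $\mathrm{Hom}(E,\R^d/E)$, and the Jacobian
of $g$ at $E$ is $\alpha(g,E)^{-d}$. In particular,
\begin{equation}\label{eq:jac}
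\int_{M_j}\alpha(g,E)^{-d}\,dm(E)=1 .
\end{equation}

The cotangent space at $E$ consists of the $d\times d$ matrices $N$ with
$\im N\subseteq E\subseteq\ker N$, and $g$ acts on covectors by
$(E,N)\mapsto(gE,gNg^{-1})$. Let $Z$ be the compact space of pairs $z=(E,N)$ with
$|N|=1$. The group acts on $Z$ by this formula followed by normalization. Put
\[
\alpha(g,z)=\alpha(g,E),\qquad \rho(g,z)=|gNg^{-1}| .
\]
Any product $\varphi=\alpha^a\rho^b$ of real powers is a positive smooth cocycle:
$\varphi(gh,z)=\varphi(g,hz)\varphi(h,z)$.

Let $\mu$ be a finitely supported probability measure on $G$, and $\check\mu$ its
image under inversion. Call $\mu$ \emph{symmetric} if $\check\mu=\mu$, and say that
it \emph{generates} $\Gamma$ if its support generates $\Gamma$ as a semigroup. A
measure $\nu$ on $M_j$ is \emph{stationary} if
$\nu=\sum_\gamma\mu(\gamma)\,\gamma_*\nu$. For $\nu=fm$ this reads $T_\mu f=f$,
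where
\[
T_\mu f(E)=\sum_\gamma\mu(\gamma)\,\alpha(\gamma^{-1},E)^{-d}f(\gamma^{-1}E)
\]
is the transfer operator. It preserves positivity and integrals, and
$T_{\mu*\mu'}=T_\mu T_{\mu'}$.

Let $\Delta\ge0$ be the Laplacian of $M_j$ and $\Lambda=(1+\Delta)^{1/2}$. The
Sobolev space $H^s=H^s(M_j)$ has norm $\|\Lambda^sf\|_{L^2}$. The \emph{essential
norm} $\|T\|_{\ess,s}$ of an operator on $H^s$ is its distance from the compact
operators.

\paragraph{Remark on pseudodifferential operators.}
Only the following textbook facts about classical operators on a compact manifold
of dimension $n$ are needed \cite{Shu}. Principal symbols multiply under
composition and are conjugated under adjoints. Operators of negative order are
compact on $L^2$. The essential norm on $L^2$ of an operator of order zero is the
supremum of the modulus of its principal symbol. Conjugating an operator by a
diffeomorphism composes its principal symbol with the induced map of the cotangent
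bundle. Finally, $\Lambda^a$ has order $a$, its principal symbol is the $a$th power
of the length of the covector, and for $-n<a<0$ its kernel is $O(\dist^{-n-a})$.

\subsection{Example}

The case to keep in mind is $\SL_3(\Z)$ acting on the projective plane $M_1$. A
matrix with singular values $t,t,t^{-2}$, for large $t$, squeezes most of the plane
into a strip of width about $\epsilon=t^{-3}$ around a projective line. The number
of integer matrices of roughly this shape is of order $\epsilon^{-2}$, so a typical
point should lie in about $\epsilon^{-1}$ of the strips, and the strips should pass
through it in many different directions. One may therefore hope that averaging
over these matrices smooths a density. In $\SL_2(\Z)$ the corresponding intervals
cover the circle only a bounded number of times on average. This picture is only
motivation; \S\ref{sec:example} records what the theorems give in this case.

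\subsection{Assumptions}

The first assumption makes the stationary measures well defined.

\begin{assumption}\label{ass:dense}
The support of $\mu$ is finite, and generates a Zariski dense subsemigroup of $G$.
\end{assumption}

Lattices in $G$ are finitely generated and Zariski dense \cite{Mar}, so this holds
whenever a finitely supported $\mu$ generates a lattice. Let
$\lambda_1\ge\cdots\ge\lambda_d$ be the Lyapunov exponents of $\mu$; they sum to
zero. Assumption \ref{ass:dense} has the following classical consequences, due to
Furstenberg, Guivarc'h--Raugi, Goldsheid--Margulis and Le Page; see
\cite{BL,BQ16}.
\begin{enumerate}
\item[(R1)] Each $M_j$ carries exactly one stationary probability measure $\nu_j$.
There is a random point $\xi\in M_1$ with law $\nu_1$ such that, for each $n$, the
point $\xi_n=w_n^{-1}\xi$ has law $\nu_1$ and is independent of
$\gamma_1,\ldots,\gamma_n$.
\item[(R2)] $\lambda_1>\lambda_2$, and hence $\lambda_1>0$.
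\item[(R3)] For each $\iota>0$ there are $C,c>0$ such that, for all $n$ and all
$u\in\R^d\setminus\{0\}$,
\[
\Prob\bigl(|w_nu|\le e^{(\lambda_1-\iota)n}|u|\bigr)
+\Prob\bigl(\|w_n^{-1}\|\ge e^{(-\lambda_d+\iota)n}\bigr)\le Ce^{-cn}.
\]
\end{enumerate}

The second assumption is needed only for the converse.

\begin{assumption}\label{ass:integer}
The support of $\mu$ is contained in $\SL_d(\Z)$.
\end{assumption}

Its role is that $w_n^{-1}$ then permutes the non-zero integer vectors, and so
cannot make any of them shorter than $1$.

\section{Results}

The three theorems are collected here, and each is repeated where it is proved.
The first gives densities on all Grassmannians at once. The second gives more
regularity on a chosen Grassmannian. The third limits the regularity available
to integer matrices.

\begin{theorem}
Let $\Gamma$ be a lattice in $\SL_d(\R)$, $d\ge3$, and let $0\le s<1/4$. There is a
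symmetric, finitely supported $\mu$ generating $\Gamma$ such that, for every
$1\le j\le d-1$, the measure $\nu_j$ has a density in $H^s(M_j)$.
\end{theorem}

\begin{theorem}
Let $\Gamma$ be a lattice in $\SL_d(\R)$, $d\ge3$, let $1\le j\le d-1$, and let
$0\le 2s<\max(j,d-j)-1$. There is a finitely supported $\mu$ generating $\Gamma$
such that $\nu_j$ has a density in $H^s(M_j)$.
\end{theorem}

\begin{theorem}
Under Assumptions \ref{ass:dense} and \ref{ass:integer}, $\nu_1$ does not have a
density in $H^{(d-2)/2}(M_1)$.
\end{theorem}

Taking $j=1$ in the second theorem and comparing with the third gives an exact
answer.

\begin{corollary}\label{cor:exact}
Let $d\ge3$ and $s\ge0$. Some finitely supported measure generating $\SL_d(\Z)$
has a stationary density in $H^s$ on projective space if and only if $s<(d-2)/2$.
\end{corollary}

\setcounter{theorem}{0}

\subsection{Upper Bound on the Essential Norm}

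The two lemmas of this section reduce the existence of a density to estimates on
finite sums of cocycles. Neither involves a lattice. The first is the index
argument used in \cite{BQ18}.

\begin{lemma}\label{lem:index}
Under Assumption \ref{ass:dense}, if $s\ge0$ and $\|T_\mu\|_{\ess,s}<1$ on $M_j$,
then $\nu_j$ has a density in $H^s$.
\end{lemma}

\begin{proof}
The operator $1-T_\mu$ is the sum of an invertible operator and a compact one, so
it is Fredholm of index zero. It is not onto, because every function in its range
has integral zero. Hence $T_\mu f=f$ for some non-zero $f\in H^s$, which we may
take to be real. Now $|f|\le T_\mu|f|$ and the two sides have the same integral, so
they are equal. The positive and negative parts of $f$ are therefore both fixed by
$T_\mu$. By (R1), each is the density of a multiple of $\nu_j$. Thus $fm$ is a
non-zero multiple of $\nu_j$.
\end{proof}

\begin{lemma}\label{lem:symbol}
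For every finitely supported $\mu$ and all real $s$ and $q$,
\[
\|T_\mu\|_{\ess,s}^2\le
\Bigl(\sup_{z\in Z}\sum_\gamma\mu(\gamma)\,\rho(\gamma,z)^{2s-q}\Bigr)
\Bigl(\sup_{z\in Z}\sum_\gamma\check\mu(\gamma)\,
\alpha(\gamma,z)^{-d}\rho(\gamma,z)^{-q}\Bigr).
\]
\end{lemma}

\begin{proof}
The formula $U_\gamma f(E)=\alpha(\gamma^{-1},E)^{-d/2}f(\gamma^{-1}E)$ defines a
unitary operator on $L^2$. If $D_\gamma$ is multiplication by
$\alpha(\gamma,\cdot)^{d/2}$, then $T_\mu=\sum_\gamma\mu(\gamma)U_\gamma D_\gamma$.
We must bound the essential norm on $L^2$ of
\[
\Lambda^sT_\mu\Lambda^{-s}=\sum_\gamma\mu(\gamma)\,U_\gamma W_\gamma,
\qquad W_\gamma=(U_\gamma^{-1}\Lambda^sU_\gamma)D_\gamma\Lambda^{-s}.
\]
Each $W_\gamma$ is pseudodifferential of order zero, with principal symbol
$\alpha(\gamma,z)^{d/2}\rho(\gamma,z)^s$. Choose operators $X_\gamma$ and $Y_\gamma$
of order zero with principal symbols
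\[
\alpha(\gamma,z)^{d/2}\rho(\gamma,z)^{q/2}
\qquad\text{and}\qquad\rho(\gamma,z)^{s-q/2}
\]
respectively. Then $W_\gamma-X_\gamma Y_\gamma$ is compact.

In any $C^*$-algebra,
$\|\sum a_ib_i\|^2\le\|\sum b_i^*b_i\|\,\|\sum a_ia_i^*\|$, as one sees by
multiplying a row by a column. Applying this in the algebra of bounded operators
modulo compact ones,
\[
\|T_\mu\|_{\ess,s}^2\le
\Bigl\|\sum_\gamma\mu(\gamma)\,Y_\gamma^*Y_\gamma\Bigr\|_{\ess,0}\,
\Bigl\|\sum_\gamma\mu(\gamma)\,U_\gamma X_\gamma X_\gamma^*U_\gamma^{-1}
\Bigr\|_{\ess,0}.
\]
Both sums are pseudodifferential operators of order zero. The principal symbol of
the first is $\sum_\gamma\mu(\gamma)\rho(\gamma,z)^{2s-q}$. By the cocycle identity,
that of the second is
\[
\sum_\gamma\mu(\gamma)\,\alpha(\gamma,\gamma^{-1}z)^{d}\rho(\gamma,\gamma^{-1}z)^{q}
=\sum_\gamma\mu(\gamma)\,\alpha(\gamma^{-1},z)^{-d}\rho(\gamma^{-1},z)^{-q}.
\]
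Taking suprema of the symbols finishes the proof.
\end{proof}

\subsection{Existence of Densities via Rounding to the Lattice}

The sums in Lemma \ref{lem:symbol} would be easy to estimate if $\mu$ were
invariant under rotations. A measure on a lattice cannot be, but it can behave as
if it were, up to a constant factor.

Fix a lattice $\Gamma$ and a Haar measure $\vol$ on $G$. Let
$O=\{h\in G:\|h\|<2,\ \|h^{-1}\|<2\}$. This set is open and relatively compact, and
$KOK=O$. For $g\in G$ put
\[
S_g=\sum_{\gamma\in\Gamma}\vol(Og\cap\gamma O),\qquad
\mu_g(\gamma)=\frac{\vol(Og\cap\gamma O)}{S_g}.
\]
When $S_g>0$, this is a probability measure on the finite set
$\Gamma\cap OgO^{-1}$. Since $\vol$ is invariant on both sides,
\begin{equation}\label{eq:sym}
\check\mu_g=\mu_{g^{-1}},\qquad
\mu_{\kappa g\kappa'}=\mu_g\quad(\kappa,\kappa'\in K).
\end{equation}

\begin{lemma}\label{lem:round}
Let $\varphi=\alpha^a\rho^b$. There is a constant $C$ such that, for all $g$ outside
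a compact subset of $G$, the measure $\mu_g$ is defined and
\[
\sup_{z\in Z}\sum_\gamma\mu_g(\gamma)\,\varphi(\gamma,z)
\le C\sup_{z\in Z}\int_K\varphi(g,\kappa z)\,d\kappa .
\]
\end{lemma}

\begin{proof}
The function $\Phi(x)=\sum_{\gamma\in\Gamma}\one_O(\gamma x)$ on $\Gamma\backslash G$
is bounded by the cardinality of $\Gamma\cap OO^{-1}$. The action of $G$ on
$\Gamma\backslash G$ is mixing \cite{HM}, so as $g\to\infty$,
\[
S_g=\int_{\Gamma\backslash G}\Phi(xg^{-1})\Phi(x)\,dx
\longrightarrow\frac{\vol(O)^2}{\vol(\Gamma\backslash G)}>0 .
\]
Thus $S_g\ge c$ outside a compact set. Next,
\[
S_g\sum_\gamma\mu_g(\gamma)\,\varphi(\gamma,z)
=\int_O\sum_\gamma\one_O(\gamma hg^{-1})\,\varphi(\gamma,z)\,dh .
\]
In every non-zero term, $\gamma=h'gh^{-1}$ with $h,h'\in O$, so the cocycle identity
gives $\varphi(\gamma,z)\le C\varphi(g,h^{-1}z)$. The number of such terms is
$\Phi(hg^{-1})\le C$. The right side is therefore at most
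\[
C\int_O\varphi(g,h^{-1}z)\,dh
=C\int_O\int_K\varphi(g,\kappa h^{-1}z)\,d\kappa\,dh,
\]
where the equality uses $OK=O$.
\end{proof}

It remains to choose $g$. For $1\le k\le d-1$, let $P$ be the projection onto the
first $k$ coordinates and $Q=1-P$. For $0<\epsilon<1$ put
\[
g_{k,\epsilon}=\epsilon^{-(d-k)/d}(P+\epsilon Q),\qquad
\mu_{k,\epsilon}=\mu_{g_{k,\epsilon}} .
\]
The inverse of $g_{k,\epsilon}$ is conjugate under $K$ to $g_{d-k,\epsilon}$, so
Eq.~\ref{eq:sym} gives $\check\mu_{k,\epsilon}=\mu_{d-k,\epsilon}$.

\begin{lemma}\label{lem:gap}
Let $s\ge0$ and $q<2s+\frac12$, and suppose that either $q=0$ or $0<q<|k-j|$. Then
on $M_j$, for all sufficiently small $\epsilon$,
\[
\|T_{\mu_{k,\epsilon}}\|_{\ess,s}^2\le C\epsilon^{\,q-2s},
\]
with $C$ independent of $\epsilon$.
\end{lemma}

\begin{proof}
Write $g=g_{k,\epsilon}$ and $\eta=q-2s<1/2$. By Lemmas \ref{lem:symbol} and
\ref{lem:round}, it suffices to show that, uniformly in $z$,
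\begin{align}
\int_K\rho(g,\kappa z)^{-\eta}\,d\kappa&\le C\epsilon^\eta,\label{eq:forward}\\
\int_K\alpha(g^{-1},\kappa z)^{-d}\rho(g^{-1},\kappa z)^{-q}\,d\kappa&\le C.
\label{eq:backward}
\end{align}
Two observations will be used. First, if $u$ is uniform on the unit sphere of a
Euclidean space and $F$ is a subspace, then $\Ex|\pi_Fu|^{-p}<\infty$ for
$0<p<\dim F$.Second, let $(E,N)\in Z$, and let $a\ge d^{-1/2}$ be the largest singular value of
$N$. There are unit vectors $x,\ell$ with $N\ell=ax$ and $N^{\mathsf T}x=a\ell$.
Because $\im N\subseteq E\subseteq\ker N$, we have $x\in E$ and $\ell\in E^\perp$.

\emph{Proof of Eq.~\ref{eq:forward}.} We have
\[
gNg^{-1}=PNP+\epsilon^{-1}PNQ+\epsilon\,QNP+QNQ ,
\]
so $\epsilon^{-1}|\langle e_1,Ne_d\rangle|\le\rho(g,(E,N))\le\epsilon^{-1}$. The
upper bound deals with $\eta\le0$. For $0<\eta<1/2$, the lower bound shows that the
integral is at most $\epsilon^\eta\,\Ex|\langle u',Nu\rangle|^{-\eta}$, where
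$z=(E,N)$ and $(u',u)$ is a uniformly distributed orthonormal pair. Given $u$, the
vector $u'$ is uniform on the sphere of $u^\perp$, so
\[
\Ex|\langle u',Nu\rangle|^{-\eta}=C\,\Ex|\pi_{u^\perp}Nu|^{-\eta}.
\]
Since $Nu\in E$,
\[
|\pi_{u^\perp}Nu|=|Nu\wedge u|\ge|Nu|\,|\pi_{E^\perp}u|
\ge|\langle x,Nu\rangle|\,|\langle\ell,u\rangle|=a\langle\ell,u\rangle^2 .
\]
As $2\eta<1$, the expectation is bounded independently of $z$.

\emph{Proof of Eq.~\ref{eq:backward}.} If $q=0$ this is Eq.~\ref{eq:jac}.
Otherwise, condition on the first component of $\kappa z$. This component has law
$m$ and determines the factor $\alpha^{-d}$. By Eq.~\ref{eq:jac}, it is then enough
to bound the average of $\rho(g^{-1},\cdot)^{-q}$ over the orbit of an arbitrary
point $(E,N)$ under the stabilizer of $E$ in $K$. Under this averaging, $x$ is
uniform on the sphere of $E$, and $\ell$ is uniform on the sphere of $E^\perp$.
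Now
\[
g^{-1}Ng=PNP+\epsilon\,PNQ+\epsilon^{-1}QNP+QNQ ,
\]
and so $\rho(g^{-1},(E,N))\ge\max(|NP|,|QN|)$.

If $k>j$, the subspace $F=E^\perp\cap\im P$ has dimension at least $k-j$, and
$|NP|\ge|N\pi_F|\ge a|\pi_F\ell|$. If $k<j$, the subspace $F=E\cap\im Q$ has
dimension at least $j-k$, and $|QN|\ge|\pi_FN|\ge a|\pi_Fx|$. In both cases $F$
depends only on $E$, and $q<\dim F$. The first observation gives a bound depending
only on $d$ and $q$.
\end{proof}

\begin{theorem}\label{thm:all}
Let $\Gamma$ be a lattice in $\SL_d(\R)$, $d\ge3$, and let $0\le s<1/4$. There is a
symmetric, finitely supported $\mu$ generating $\Gamma$ such that, for every
$1\le j\le d-1$, the measure $\nu_j$ has a density in $H^s(M_j)$.
\end{theorem}

\begin{proof}
The measure $\mu_\epsilon=\mu_{1,\epsilon}*\mu_{d-1,\epsilon}$ is symmetric. Since
$s<1/4$, we can pick $q$ with $4s<q<2s+\frac12<1$. For each $j$,
\[
|1-j|+|d-1-j|=d-2\ge1,
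\]
so Lemma \ref{lem:gap} applies with this $q$ to at least one of the two factors of
$\mu_\epsilon$. Apply it to the other factor with $0$ in place of $q$. The
essential norm is submultiplicative, so on every $M_j$,
\[
\|T_{\mu_\epsilon}\|_{\ess,s}^2\le C\epsilon^{\,q-4s}.
\]
Fix $\epsilon$ so that the right side is less than $1/4$. Let $\mu_0$ be uniform on
a finite symmetric generating set of $\Gamma$, and put
$\mu=(1-t)\mu_\epsilon+t\mu_0$. For small $t>0$ we have $\|T_\mu\|_{\ess,s}<1$ on
every $M_j$, and Lemma \ref{lem:index} applies.
\end{proof}

\begin{theorem}\label{thm:one}
Let $\Gamma$ be a lattice in $\SL_d(\R)$, $d\ge3$, let $1\le j\le d-1$, and let
$0\le 2s<\max(j,d-j)-1$. There is a finitely supported $\mu$ generating $\Gamma$
such that $\nu_j$ has a density in $H^s(M_j)$.
\end{theorem}

\begin{proof}
Choose $k\in\{1,d-1\}$ with $|k-j|=\max(j,d-j)-1$, and then $q$ with
$2s<q<\min(|k-j|,2s+\frac12)$. By Lemma \ref{lem:gap},
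$\|T_{\mu_{k,\epsilon}}\|_{\ess,s}\to0$ as $\epsilon\to0$. Mix in a small multiple
of $\mu_0$ as before, and apply Lemma \ref{lem:index}.
\end{proof}

\emph{Remark:} No exact relation among the weights is involved. The condition
$\|T_\mu\|_{\ess,s}<1$ is open, so both theorems hold for a non-empty open set of
probability vectors on the support of $\mu$.

\subsection{The Obstruction from Rational Points}

From now on $j=1$ and $\nu=\nu_1$, and Assumptions \ref{ass:dense} and
\ref{ass:integer} are in force. Constants may depend on $\mu$. Write $[v]$ for the
line through $v$, and use the metric
\[
\dist([x],[y])=\frac{|x\wedge y|}{|x|\,|y|}\le\frac{|x-y|}{|y|}.
\]

It is easy to see that $\nu$ has no \emph{continuous} density $f$. If it had, the
function $F(v)=|v|^{-d}f([v])$ on $\Z^d\setminus\{0\}$ would be positive somewhere,
would vanish at infinity, and would satisfy
$F(v)=\sum_\gamma\mu(\gamma)F(\gamma^{-1}v)$. Its maximizers would form a finite
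invariant set, contrary to Zariski density. A function in $H^{(d-2)/2}$ cannot be
evaluated at points, however. The remedy is to average it over small balls around
many rational points, and to compute the average in two ways.

For a set $A\subseteq M_1$ of positive measure, let $m_A$ be $m$ conditioned on
$A$. For large $R$, put
\[
V_R=\{v\in\Z^d:R/2<|v|\le R\},\qquad
B_v=\{y:\dist(y,[v])\le R^{-d}\},\qquad
\sigma_R=\frac1{\#V_R}\sum_{v\in V_R}m_{B_v}.
\]
Define the energy of a measure $\sigma$ by
$I(\sigma)=\iint\dist(y,y')^{-1}\,d\sigma(y)\,d\sigma(y')$, and set $s_0=(d-2)/2$.
Since $M_1$ has dimension $d-1$, the kernel of $\Lambda^{-2s_0}$ is
$O(\dist^{-1})$. Hence every positive measure $\sigma$ with a bounded density
satisfies
\begin{equation}\label{eq:trace}
\|\sigma\|_{H^{-s_0}}^2\le C\,I(\sigma).
\end{equation}
The next lemma is proved in Appendix \ref{app:energy}.

\begin{lemma}\label{lem:energy}
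\textup{(a)} $I(\sigma_R)$ is bounded as $R\to\infty$.

\textup{(b)} If $A$ is the image of some $B_v$ under an element of $G$, and
$\diam A\le1/2$, then
\[
I(m_A)\le\frac{C}{\diam A}\,\log\frac2{m(A)},
\]
where $C$ depends only on $d$.
\end{lemma}

The first computation of the average uses only regularity.

\begin{lemma}\label{lem:one}
If $f\in H^{s_0}$, then $\int f\,d\sigma_R\to\int f\,dm$ as $R\to\infty$.
\end{lemma}

\begin{proof}
For smooth $f$ this is the convergence of Riemann sums over an annulus. Smooth
functions are dense in $H^{s_0}$, and the $\sigma_R$ are bounded in the dual space
$H^{-s_0}$, by Eq.~\ref{eq:trace} and Lemma \ref{lem:energy}(a).
\end{proof}

The second computation uses stationarity. Each ball is pulled back along the walk
until it is long enough for Lemma \ref{lem:energy}(b) to be effective. Define the
stopping time
\[
\tau_v=\min\bigl\{n\ge0:\diam(w_n^{-1}B_v)\ge(n+1)^{-2}\bigr\},
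\]
where $w_0$ is the identity.

\begin{lemma}\label{lem:stop}
For all sufficiently large $R$ and all $v\in V_R$, the following hold, with
constants independent of $R$ and $v$.
\begin{enumerate}
\item[\textup{(a)}] $\tau_v\ge c\log R$.
\item[\textup{(b)}] Almost surely, $\xi\in B_v$ implies $\tau_v<\infty$.
\item[\textup{(c)}] If $\tau_v=n$ and $A=w_n^{-1}B_v$, then
\begin{gather}
m(A)\le C\,m(B_v)\,R^d\,|w_n^{-1}v|^{-d},\label{eq:mass}\\
I(m_A)\le Cn^3,\label{eq:needle}\\
R^{d-1}\le3(n+1)^2\|w_n^{-1}\|.\label{eq:late}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L\ge1$ bound $\|\gamma\|$ and $\|\gamma^{-1}\|$ on the support of $\mu$. Each
such $\gamma^{-1}$ acts on $M_1$ with Lipschitz constant at most $L^4$, and
$\log\alpha(\gamma^{-1},\cdot)$ has Lipschitz constant at most $2L^2$. If
$\tau_v=n$, then $(n+1)^{-2}\le2R^{-d}L^{4n}$, which gives (a).

By the cocycle identity,
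\[
\log\alpha(w_n^{-1},y)=\sum_{i=0}^{n-1}\log\alpha(\gamma_{i+1}^{-1},w_i^{-1}y).
\]
If $n\le\tau_v$, the $i$th term varies by at most $2L^2(i+1)^{-2}$ as $y$ ranges
over $B_v$. These bounds are summable, so
\begin{equation}\label{eq:distortion}
\alpha(w_n^{-1},y)\ge c\,\frac{|w_n^{-1}v|}{|v|}\ge\frac cR
\qquad(y\in B_v,\ n\le\tau_v).
\end{equation}
The second inequality holds because $w_n^{-1}v$ is a non-zero integer vector.

If $\xi\in B_v$ and $\tau_v=\infty$, then Eq.~\ref{eq:distortion} gives
$\alpha(w_n,\xi_n)=\alpha(w_n^{-1},\xi)^{-1}\le CR$ for every $n$. But $\xi_n$ is
independent of $w_n$, so by (R2) and (R3) the probability of this inequality tends
to zero as $n\to\infty$. This proves (b).

For (c), note that $m(A)=\int_{B_v}\alpha(w_n^{-1},y)^{-d}\,dm(y)$. Thus
Eq.~\ref{eq:mass} follows from Eq.~\ref{eq:distortion}. The same formula gives
$m(A)\ge cL^{-dn}R^{-d(d-1)}$, so $\log(2/m(A))\le Cn$ by (a). By the minimality
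of $\tau_v$,
\[
(n+1)^{-2}\le\diam A\le L^4n^{-2},
\]
and the right side is at most $1/2$ for large $R$, again by (a). Lemma
\ref{lem:energy}(b) now yields Eq.~\ref{eq:needle}.

Finally, every point of $B_v$ has the form $[v+e]$ with $|e|\le\sqrt2\,R^{1-d}$.
Since $|w_n^{-1}v|\ge1$,
\[
\dist\bigl([w_n^{-1}(v+e)],[w_n^{-1}v]\bigr)
\le\frac{|w_n^{-1}e|}{|w_n^{-1}v|}\le\sqrt2\,R^{1-d}\|w_n^{-1}\| .
\]
So $(n+1)^{-2}\le\diam A\le3R^{1-d}\|w_n^{-1}\|$, which is Eq.~\ref{eq:late}.
\end{proof}

\begin{lemma}\label{lem:zero}
If $\nu=fm$ with $f\in H^{s_0}$, then $\int f\,d\sigma_R\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The event $\{\tau_v=n\}$ depends only on $\gamma_1,\ldots,\gamma_n$. By (R1) and
Lemma \ref{lem:stop}(b),
\[
\nu(B_v)=\sum_n\Prob\bigl(\tau_v=n,\ \xi_n\in w_n^{-1}B_v\bigr)
=\sum_n\Ex\bigl[\one_{\{\tau_v=n\}}\,\nu(w_n^{-1}B_v)\bigr].
\]
When $\tau_v=n$ and $A=w_n^{-1}B_v$, Eqs.~\ref{eq:trace}, \ref{eq:mass} and
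\ref{eq:needle} give
\[
\nu(A)=m(A)\int f\,dm_A\le C\,m(A)\,I(m_A)^{1/2}
\le C\,n^{3/2}\,m(B_v)\,R^d\,|w_n^{-1}v|^{-d},
\]
where $C$ now includes the norm of $f$. Divide by $m(B_v)$ and average over $v$.
Since $\#V_R\ge cR^d$, Lemma \ref{lem:stop}(a) gives
\begin{equation}\label{eq:sum}
\int f\,d\sigma_R\le C\sum_{n\ge c\log R}n^{3/2}\,
\Ex\sum_{v\in V_R}\one_{\{\tau_v=n\}}\,|w_n^{-1}v|^{-d}.
\end{equation}

The next step shows that stopping is always a large deviation. Because $d\ge3$ and
$\lambda_2<\lambda_1$,
\[
-\lambda_d=\lambda_1+\cdots+\lambda_{d-1}<(d-1)\lambda_1 .
\]
Fix $\iota>0$ with $-\lambda_d+2\iota\le(d-1)(\lambda_1-\iota)$. For each fixed
$u\in\Z^d\setminus\{0\}$, the event
\[
\mathcal B_n(u)=\bigl\{|w_nu|\le e^{(\lambda_1-\iota)n}|u|\bigr\}
\cup\bigl\{\|w_n^{-1}\|\ge e^{(-\lambda_d+\iota)n}\bigr\}
\]
has probability at most $Ce^{-cn}$, by (R3).

Suppose that $\tau_v=n$, and put $u=w_n^{-1}v$. I claim that $\mathcal B_n(u)$
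occurs, provided $R$ is large. We may assume
$\|w_n^{-1}\|<e^{(-\lambda_d+\iota)n}$. Since $n\ge c\log R$, we also have
$3(n+1)^2\le e^{\iota n}$. Then Eq.~\ref{eq:late} and the choice of $\iota$ give
$R\le e^{(\lambda_1-\iota)n}$. As $|u|\ge1$,
\[
|w_nu|=|v|\le R\le e^{(\lambda_1-\iota)n}|u| ,
\]
which proves the claim.

For each $n$, the map $v\mapsto w_n^{-1}v$ is injective, and sends $V_R$ to non-zero
integer vectors of length at most $RL^n$. Therefore, for $n\ge c\log R$,
\[
\Ex\sum_{v\in V_R}\one_{\{\tau_v=n\}}\,|w_n^{-1}v|^{-d}
\le\sum_{0<|u|\le RL^n}|u|^{-d}\,\Prob(\mathcal B_n(u))
\le Ce^{-cn}\log(RL^n)\le Cne^{-cn}.
\]
The right side of Eq.~\ref{eq:sum} is thus at most
$C\sum_{n\ge c\log R}n^{5/2}e^{-cn}$, and this tends to zero.
\end{proof}

\begin{theorem}\label{thm:converse}
Under Assumptions \ref{ass:dense} and \ref{ass:integer}, $\nu_1$ does not have a
density in $H^{(d-2)/2}(M_1)$.
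\end{theorem}

\begin{proof}
For such a density $f$, the integrals $\int f\,d\sigma_R$ would tend to $1$ by Lemma
\ref{lem:one}, and to $0$ by Lemma \ref{lem:zero}.
\end{proof}

\subsection{Application of the Results to the Example}\label{sec:example}

For $\SL_3(\Z)$, the measure $\mu_{2,\epsilon}$ is carried by integer matrices whose
singular values are within a factor of $4$ of $t,t,t^{-2}$, where
$t=\epsilon^{-1/3}$. Given $s<1/2$, take $t$ large and add a little weight on the
elementary matrices and their inverses. The stationary measure on the projective
plane then has a density in $H^s$. By the Sobolev embedding theorem, the density
can be placed in $L^p$ for any prescribed $p<4$. With $s<1/4$ the walk can be made
symmetric, and the densities on the plane and on the dual plane both lie in $H^s$.

In the other direction, no finitely supported measure generating $\SL_3(\Z)$ has a
stationary density on the plane that is continuous, or that lies in $H^{1/2}$. The
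same is true for its Zariski dense subgroups.

\section{Discussion}

The number $d-2$ enters the two halves of Corollary \ref{cor:exact} for different
reasons. In Lemma \ref{lem:gap} it is the dimension of $E^\perp\cap\im P$, which
counts the directions along a hyperplane that are left uncompressed when a matrix
squeezes projective space toward that hyperplane. In the converse it is the
codimension of a projective line. At the exponent $(d-2)/2$, the average of a
function over a long, thin set is controlled up to a logarithm of the thickness,
and a logarithmic loss is small enough for any large deviation bound to absorb.
When $d=2$ no direction is left uncompressed, in agreement with the singularity
theorem of \cite{GLJ}.

The construction works for every lattice, but sharpness has been proved only for
$\SL_d(\Z)$ on projective space, and so also on its dual. I do not know the optimal
exponent for cocompact lattices, or for the intermediate Grassmannians.

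Symmetry may lower the threshold. For even $d$ the measure $\mu_{d/2,\epsilon}$ is
symmetric, and Lemma \ref{lem:gap} gives every $s<(d-2)/4$ on projective space.
Whether symmetric walks can do better is left open. The proof of Lemma
\ref{lem:zero} does not extend to such exponents as it stands, because the loss on
thin sets becomes a power of their thickness.

Finally, the gain in Lemma \ref{lem:gap} comes from rotations within $E$ or
$E^\perp$. These fix the point of the Grassmannian while moving the covector. The
stabilizer in $K$ of a complete flag is finite, so this mechanism is unavailable
on the flag space.

\appendix

\section{Verification of the Energy Estimates}\label{app:energy}

\paragraph{Proof of Lemma \ref{lem:energy}(a).}
The energy $I(\sigma_R)$ is the average, over pairs $v,v'\in V_R$, of
\[
I(v,v')=\iint\dist(y,y')^{-1}\,dm_{B_v}(y)\,dm_{B_{v'}}(y').
\]
It suffices to show that $\sum_{v,v'}I(v,v')\le CR^{2d}$.

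Suppose first that $v$ and $v'$ are parallel. Then $B_v=B_{v'}$ is a ball of radius
$R^{-d}$ in a manifold of dimension at least $2$, so $I(v,v')\le CR^d$. Both vectors
are multiples of one integer vector $u$, and so the number of such pairs is at most
\[
\sum_{0<|u|\le R}(2R/|u|)^2\le CR^2R^{d-2}=CR^d .
\]
Their total contribution is at most $CR^{2d}$.

If $v$ and $v'$ are not parallel, then $|v\wedge v'|\ge1$. For $R\ge4$ this gives
$\dist([v],[v'])\ge R^{-2}\ge4R^{-d}$, whence $I(v,v')\le2/\dist([v],[v'])$. Fix
$v$. The vectors $v'\in V_R$ with $\dist([v],[v'])\le r$ lie in a cylinder of length
$2R$ and radius $rR$, so there are at most $CR\,(1+(rR)^{d-1})$ of them. Summing over
dyadic $r$ between $R^{-2}$ and $1$,
\[
\sum_{v'\text{ not parallel to }v}I(v,v')
\le C\sum_r\bigl(R\,r^{-1}+R^dr^{d-2}\bigr)\le C(R^3+R^d)\le CR^d .
\]
Summing over $v$ completes the proof. \hfill$\Box$

\paragraph{Proof of Lemma \ref{lem:energy}(b).}
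Put $\theta=\diam A$. The set $A$ is the projectivization of a convex cone. In the
affine chart centered at a point of $A$, it is therefore a convex body in
$\R^{d-1}$. Since $\theta\le1/2$, the chart changes distances and volumes on $A$ by
bounded factors.

Choose a diameter of this body, and consider any section perpendicular to it. The
body contains the two cones that join the section to the endpoints of the diameter.
So the volume of the body is at least $c\theta$ times the volume of the section. A
slab of width $2r$ perpendicular to the diameter thus contains a fraction at most
$Cr/\theta$ of the body. Also, a ball $B(y,r)$ has measure at most
$Cr^{d-1}\le Cr^2$ for $r\le1$. Hence, for $y\in A$,
\[
m_A(B(y,r))\le C\min\Bigl(\frac r\theta,\ \frac{r^2}{m(A)}\Bigr).
\]
Summing over dyadic $r\le1$,
\[
\int\frac{dm_A(y')}{\dist(y,y')}
\le C\sum_{r\ge m(A)}\frac1\theta+C\sum_{r<m(A)}\frac r{m(A)}
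\le\frac C\theta\log\frac2{m(A)} .
\]
Integrating over $y$ gives the result. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AGT} A. Avila, S. Gou\"ezel and M. Tsujii. Smoothness of solenoidal
attractors. \emph{Discrete Contin. Dyn. Syst.} 15 (2006), 21--35.

\bibitem{BPS} B. B\'ar\'any, M. Pollicott and K. Simon. Stationary measures for
projective transformations: the Blackwell and Furstenberg measures.
\emph{J. Stat. Phys.} 148 (2012), 393--421.

\bibitem{BQ16} Y. Benoist and J.-F. Quint. \emph{Random Walks on Reductive Groups}.
Springer, 2016.

\bibitem{BQ18} Y. Benoist and J.-F. Quint. On the regularity of stationary
measures. \emph{Israel J. Math.} 226 (2018), 1--14.

\bibitem{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu. Harmonic measures
versus quasiconformal measures for hyperbolic groups.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 44 (2011), 683--721.

\bibitem{BL} P. Bougerol and J. Lacroix. \emph{Products of Random Matrices with
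Applications to Schr\"odinger Operators}. Birkh\"auser, 1985.

\bibitem{Bou} J. Bourgain. Finitely supported measures on $\SL_2(\R)$ which are
absolutely continuous at infinity. In \emph{Geometric Aspects of Functional
Analysis}, Lecture Notes in Math. 2050, Springer, 2012, 133--141.

\bibitem{DKN} B. Deroin, V. Kleptsyn and A. Navas. On the question of ergodicity
for minimal group actions on the circle. \emph{Mosc. Math. J.} 9 (2009), 263--303.

\bibitem{DD} J. DeWitt and D. Dolgopyat. Conservative coexpanding on average
diffeomorphisms. Preprint, 2025.

\bibitem{EM} A. Eskin and C. McMullen. Mixing, counting, and equidistribution in
Lie groups. \emph{Duke Math. J.} 71 (1993), 181--209.

\bibitem{Fau} F. Faure. Semiclassical origin of the spectral gap for transfer
operators of a partially expanding map. \emph{Nonlinearity} 24 (2011), 1473--1498.

\bibitem{Fur71} H. Furstenberg. Random walks and discrete subgroups of Lie groups.
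In \emph{Advances in Probability and Related Topics} 1, Dekker, 1971, 1--63.

\bibitem{GLJ} Y. Guivarc'h and Y. Le Jan. Asymptotic winding of the geodesic flow
on modular surfaces and continuous fractions.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 26 (1993), 23--50.

\bibitem{HM} R. Howe and C. Moore. Asymptotic properties of unitary
representations. \emph{J. Funct. Anal.} 32 (1979), 72--96.

\bibitem{KLP} V. Kaimanovich and V. Le Prince. Matrix random products with singular
harmonic measure. \emph{Geom. Dedicata} 150 (2011), 257--279.

\bibitem{Kit} S. Kittle. Absolutely continuous Furstenberg measures. Preprint,
2023.

\bibitem{KT} P. Kosenko and G. Tiozzo. The fundamental inequality for cocompact
Fuchsian groups. \emph{Forum Math. Sigma} 10 (2022).

\bibitem{LL} F. Ledrappier and P. Lessa. Exact dimension of Furstenberg measures.
\emph{Geom. Funct. Anal.} 33 (2023).

\bibitem{LTV} H. Lee, G. Tiozzo and W. Van Limbeek. Singularity of Furstenberg
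measure for infinite covolume discrete subgroups in higher rank. Preprint, 2025.

\bibitem{LeP} \'E. Le Page. Th\'eor\`emes limites pour les produits de matrices
al\'eatoires. In \emph{Probability Measures on Groups}, Lecture Notes in Math. 928,
Springer, 1982, 258--303.

\bibitem{Leq} F. Lequen. Absolutely continuous Furstenberg measures for
finitely-supported random walks. Preprint, 2022.

\bibitem{LPX} J. Li, W. Pan and D. Xu. On the dimension of limit sets on
$\mathbb P(\R^3)$ via stationary measures: the theory and applications. Preprint,
2023.

\bibitem{LS} T. Lyons and D. Sullivan. Function theory, random paths and covering
spaces. \emph{J. Differential Geom.} 19 (1984), 299--323.

\bibitem{Mar} G. Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}.
Springer, 1991.

\bibitem{Rap} A. Rapaport. Exact dimensionality and Ledrappier--Young formula for
the Furstenberg measure. \emph{Trans. Amer. Math. Soc.} 374 (2021).

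\bibitem{Shu} M. Shubin. \emph{Pseudodifferential Operators and Spectral Theory},
2nd ed. Springer, 2001.

\end{thebibliography}

\end{document}
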